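\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\FK}{\mathcal F_K}
\newcommand{\RR}{\mathcal R}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\lcm}{\operatorname{lcm}}
\numberwithin{equation}{section}

\title[Values of CM elliptic functions]{Irrationality Exponents and a Subspace Theorem\\ for Values of CM Elliptic Functions}
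\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\wp$ be a Weierstrass function with rational invariants and complex
multiplication. We prove that $\wp(\beta)$ has irrationality exponent two
for every nonzero rational $\beta$. The same holds for $\wp'(\beta)$,
$\zeta(\beta)$, and the lemniscate sine. More generally, consider the field
generated by the exponentials of rational tangent vectors on all groups
attached to one imaginary quadratic field. Schmidt's Subspace Theorem holds
for linear forms with coefficients in this field. Linear forms in its
elements obey a lower bound with Dirichlet's exponent, and each irrational
element has Mahler exponent $d$ in degree $d$. The arithmetic input is that
supersingular primes contribute very little to the Taylor denominators,
which therefore balance the growth of order two exactly. A translation
variable on the group replaces the linear differential equation of Siegel's
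method.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

G.~V. and D.~V. Chudnovsky \cite{CC} proved that the nonzero real periods of
a CM elliptic curve over $\Q$ have irrationality exponent two. A period is a
logarithm. This paper treats the exponential map of the same curves. We
determine the exponent of its values at rational points, and we prove the
Subspace Theorem for the whole field that these values generate.

For a real irrational $\xi$, let $\mu(\xi)$ be the supremum of the $\nu$ for
which
\[
 |\xi-p/q|<q^{-\nu}
\]
has infinitely many rational solutions $p/q$. One always has $\mu(\xi)\ge2$.
We write $\|x\|$ for the maximum norm of a vector, and $H(P)$ for the maximum
norm of the coefficients of a polynomial.

\begin{mainresult}[Values of CM elliptic functions]\label{main:values}
Let $\wp$ and $\zeta$ be the Weierstrass functions of a lattice with complex
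multiplication and with $g_2,g_3\in\Q$. If $\beta^2\in\Q^\times$, then
$\wp(\beta)$, $\beta\wp'(\beta)$, $\beta\zeta(\beta)$ are real irrational
numbers, and
\[
 \mu(\wp(\beta))=\mu(\beta\wp'(\beta))=\mu(\beta\zeta(\beta))=2.
\]
The lemniscate sine satisfies $\mu(\operatorname{sl}\beta)=2$ for every
$\beta\in\Q^\times$.
\end{mainresult}

For example, the number $\xi\in(0,1)$ defined by
$\int_0^\xi(1-t^4)^{-1/2}\,dt=1$ has exponent two.

To state the general results, fix an imaginary quadratic field $K$. A
connected commutative algebraic group $G$ over $\Q$ is \emph{of type $K$} if
it is an extension of an abelian variety $A$ by a vector group, where
$A_{\Qbar}$ is isogenous to a power of an elliptic curve with CM by $K$. For
$\beta\in\Lie G(\Q)$ put
\[
 \theta=\exp_G(\beta)\in G(\R),
\]
and let $\Q(\theta)\subset\R$ be the field generated by the affine
coordinates of $\theta$. Let $\FK$ be the union of the fields $\Q(\theta)$
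over all such pairs $(G,\beta)$. It is a field, since pairs can be
multiplied.

The field $\FK$ contains the numbers of Theorem~\ref{main:values} for all
lattices with CM by $K$ at once. By restriction of scalars, it also contains
the symmetric functions of the conjugate values $\wp^\sigma(\beta^\sigma)$,
for every curve over a number field with CM by $K$ and every nonzero
algebraic $\beta$.

\begin{mainresult}[Linear forms]\label{main:linear}
Let $\xi_1,\ldots,\xi_n\in\FK$ be linearly independent over $\Q$. For every
$\varepsilon>0$ there is $c>0$ such that
\[
 |x_1\xi_1+\cdots+x_n\xi_n|\ge c\,\|x\|^{-(n-1)-\varepsilon}
 \qquad(x\in\Z^n\setminus\{0\}).
\]
\end{mainresult}

By the box principle, $n-1$ cannot be lowered. The proof is effective, in the
sense specified in Section~\ref{sec:audit}.

\begin{mainresult}[Subspace Theorem]\label{main:subspace}
Let $n\ge2$, and let $L_1,\ldots,L_n$ be linearly independent linear forms in
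$n$ variables with coefficients in $\FK$. For every $\varepsilon>0$, the
nonzero $x\in\Z^n$ with
\[
 |L_1(x)\cdots L_n(x)|\le\|x\|^{-\varepsilon}
\]
lie in finitely many proper subspaces of $\Q^n$.
\end{mainresult}

Let $w_d$ and $w_d^*$ be the exponents of Mahler and Koksma in degree $d$,
normalized as in \cite[Chapter~3]{Bugeaud}. Thus $\mu=w_1+1$, and both
exponents equal $d$ for almost every real number.

\begin{corollary}\label{cor:mahler}
Every irrational $\xi\in\FK$ is transcendental and satisfies
$w_d(\xi)=w_d^*(\xi)=d$ for all $d\ge1$. If $\xi_1,\ldots,\xi_t\in\FK$ are
algebraically independent, then for every $d\ge1$ and $\varepsilon>0$ there
is $c>0$ with
\[
 |P(\xi_1,\ldots,\xi_t)|\ge c\,H(P)^{1-\binom{d+t}{t}-\varepsilon}
\]
for all nonzero integer polynomials $P$ of total degree at most $d$.
\end{corollary}

The group and the tangent vector must be defined over $\Q$. We do not obtain
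exponent two for $\wp(\beta)$ at an arbitrary algebraic point, or for curves
without complex multiplication. Section~\ref{sec:audit} locates both
restrictions in the proof.

\subsection{Periods and values}
The theory of periods has advanced since \cite{CC}, which builds on the proof
of $\mu(\pi)=2$ in \cite{OAI}. OpenAI has announced that every irrational real
number in the field generated over $\Qbar$ by iterated integrals on algebraic
curves has exponent two. We know this statement through its quotation in
\cite[(4.1)]{gaps}. It contains the theorems of \cite{CC}. It concerns
integrals with algebraic endpoints, whereas here the integral is rational and
the endpoint is the transcendental number being approximated. The announced
proof of Schanuel's conjecture \cite{Schanuel} concerns the ordinary
exponential. Neither announcement is used below.

Optimal exponents for the numbers $e^r$, $r\in\Q$, are classical. For rational
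$E$-functions at rational points, exponent two was announced by Chudnovsky
\cite{Ch84}, proved under additional hypotheses by Zudilin \cite{Zudilin}, and
proved in general by Fischler and Rivoal \cite{FR}. Those arguments need an
entire function and a linear differential equation, and $\wp$ provides
neither.

In the elliptic case, the analogue of the Lindemann--Weierstrass theorem for
CM curves was begun by Chudnovsky \cite{Ch80} and completed by Philippon
\cite{Philippon} and W\"ustholz \cite{Wustholz}. The quantitative versions
known to us, such as \cite{Jabbouri}, have an unspecified constant factor in
the exponent. We know of no earlier determination of the irrationality
exponent of such a value.

\subsection{Two ingredients}
The first ingredient is arithmetic. On the disk $|z|\le\sqrt T$, a theta
function has size $e^{O(T)}$, so its coefficient of order $s\le T$ is at most
$T^{-s/2}e^{O(T)}$. An ordinary prime $p\le T$ can put about $p^{s/(p-1)}$
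into the denominator of the coefficient of order $s$ of an elliptic function.
A supersingular prime puts in only about $p^{s/(p^2-1)}$. On a CM curve half
of the primes are supersingular, so the denominator is $T^{s/2}e^{O(T)}$. The
two main terms cancel, as they do for an $E$-function.

The second ingredient is a variable point $Y\in G$. Instead of a function
$f(\exp z\beta)$ we approximate $f(Y+\exp z\beta)$ for all $Y$ at once, with
coefficients of large fixed degree in $Y$. The numbers of equations and
unknowns grow in almost the same proportion. Along the curve
$Y=\exp((1-z)\beta)$, the function being approximated is the constant
$f(\theta)$. Differentiation along this curve therefore creates no new
transcendental numbers. At $z=1$ the curve passes through the rational point
$Y=0$, where the derivatives give integer vectors.

\subsection{Proof dependencies}
The proof uses the following standard results: Deuring's reduction theorem,
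the formulas of Chebyshev and Mertens, the covolume formula for the height of
a subspace, and the effective Nullstellensatz. Each is stated where it is
applied. No interpolation theorem from \cite{CC,OAI} is needed.

Several ideas have earlier sources.
\begin{itemize}[leftmargin=2em]
\item Extra divisibility at supersingular primes is studied by Katz
\cite{Katz}. To our recollection, its use in transcendence goes back to
Chudnovsky \cite{Ch80}.
\item The variable $Y$ is a group version of the graded Pad\'e approximation
of \cite{Ch84,FR}. The dimension count also resembles Steinmetz's treatment
of moving targets \cite{Steinmetz}.
\item Estimating one leading coefficient differently at different places is
part of Bost's slope method \cite{Bost}.
\item Weights of subspaces are used as by Faltings and W\"ustholz \cite{FW}
in their proof of Schmidt's theorem \cite{Schmidt}.
\end{itemize}

\section{The central statement and the structure of its proof}\label{sec:central}

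\subsection{Reduction to a dense curve}
Call $(G,\beta)$ \emph{reduced} if the curve $z\mapsto(z,\exp z\beta)$ is
Zariski dense in $\Ga\times G$.

\begin{lemma}\label{lem:reduced}
Every finite subset of $\FK$ lies in $\Q(\theta)$ for some reduced pair.
\end{lemma}
\begin{proof}
Among the pairs whose field contains the subset, choose one with $\dim G$
least. The Zariski closure $G'$ of the curve is the smallest algebraic
subgroup of $\Ga\times G$ whose Lie algebra contains $(1,\beta)$. It is
connected and defined over $\Q$. Its image in $G$ is of type $K$ and has
$\beta$ in its Lie algebra. By minimality this image is $G$.

If $G'\ne\Ga\times G$, then $G'$ meets $\Ga\times0$ trivially. It is then the
graph of a homomorphism $\chi:G\to\Ga$ with $d\chi(\beta)=1$. An abelian
variety has no nonzero map to $\Ga$, so $\chi$ is nonzero on the vector
subgroup of $G$ and has a section. Thus $G=\ker\chi\times\Ga$, and the last
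coordinate of $\theta$ is rational. Deleting it contradicts minimality.
\end{proof}

If $G=0$, all the numbers are rational, and Theorems~\ref{main:linear}
and~\ref{main:subspace} are immediate. From now on fix a reduced pair with
$G\ne0$. Let $\pi:G\to A$ be the projection and $V$ its kernel, and put
$g=\dim A$ and $h=\dim V$. A nonzero vector group is not reduced, so $g\ge1$.

Choose an effective ample divisor $D$ on $A$, defined over $\Q$, whose
support avoids $0$ and $\pi(\theta)$. Then
\[
 U=\pi^{-1}(A\setminus D)
\]
is an affine open set containing $0$ and $\theta$. Each element of
$\Q(\theta)$ is a quotient of two values $f(\theta)$ with $f\in\Q[U]$.

\subsection{Weights and stability}
Let $M=(M_{lj})$ be an $n\times n$ matrix over $\Q[U]$ with $\det M\ne0$, and
let $M_1,\ldots,M_n$ be its columns. Fix real weights $c_1,\ldots,c_n$ with
sum zero.

Let $B\subseteq\Q^n$ be a nonzero space of row vectors, with basis
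$b_1,\ldots,b_r$. An $r$-element set $J\subseteq\{1,\ldots,n\}$ is
\emph{admissible for $B$} if
\[
 \det(b_aM_j)_{a\le r,\ j\in J}\ne0\quad\text{in }\Q[U].
\]
Put
\[
 w(B)=\max_{J\text{ admissible}}\ \sum_{j\in J}c_j .
\]
Then $w(\Q^n)=0$. Call $(M,c)$ \emph{stable} if $w(B)>0$ for every proper
nonzero $B$. This is a condition on functions; it does not refer to their
values at $\theta$.

\begin{proposition}[A full system of small integer vectors]\label{prop:central}
Suppose that $(M,c)$ is stable, and let $\varepsilon>0$. For every
sufficiently large real $Q$ there are $n$ linearly independent vectors
$b\in\Z^n$ with
\[
 |bM_j(\theta)|\le Q^{-c_j+\varepsilon}\qquad(1\le j\le n).
\]
\end{proposition}

\subsection{Plan of the argument}
Sections~\ref{sec:spaces} and~\ref{sec:denominators} prove the growth and
denominator estimates. Section~\ref{sec:auxiliary} constructs a vector of
functions of $(z,Y)$ with prescribed orders at $z=0$. In
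Section~\ref{sec:rank}, stability shows that its Wronskian is nonzero, and
the small height of the vector bounds the order of that Wronskian at $z=1$.
Section~\ref{sec:vectors} extracts the integer vectors. The main results are
deduced in Section~\ref{sec:conclusion}.

\section{The function spaces and their growth}\label{sec:spaces}

For $N\ge1$, let $\RR_N\subset\Q[U]$ consist of the functions that have degree
at most $N$ on the fibers of $\pi$ and have poles bounded by $N\pi^*D$. These
spaces exhaust $\Q[U]$, and $\RR_N\RR_{N'}\subseteq\RR_{N+N'}$. Put
$d_N=\dim\RR_N$.

Let $\partial$ be the invariant derivation defined by $\beta$. It does not
raise the degree on the fibers, and it maps $\RR_N$ into $\RR_{N+1}$. Define a
ring homomorphism and a derivation by
\[
 \tau f=\sum_{s\ge0}\frac{z^s}{s!}\,\partial^sf\in\Q[U][[z]],
 \qquad
 \nabla=\frac{\partial}{\partial z}-\partial .
\]
The series $\tau f$ is the expansion of $f(Y+\exp z\beta)$. It satisfies
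\begin{equation}\label{eq:tau}
 \tau f\equiv f\pmod z,\qquad \nabla\tau f=0 .
\end{equation}

Let $\vartheta$ be a theta function with divisor $D$, pulled back to
$\Lie G(\C)$. Normalize it so that $|\vartheta(u)|e^{-\mathcal H(u,u)}$ is a
function on $A(\C)$, where $\mathcal H$ is a Hermitian form. Then
$\vartheta(u)\ne0$ whenever $\exp u\in U$.

\begin{lemma}\label{lem:spaces}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item For fixed $\kappa$, one has $d_{N+\kappa}/d_N\to1$ as $N\to\infty$.
\item For $f\in\RR_N$, the function $\vartheta(u)^Nf(\exp u)$ is entire and is
bounded by $\exp(C_f(1+\|u\|^2))$.
\item Let $\varphi_l\in\C[z]\otimes\RR_N$ and $f_l\in\RR_\kappa$. If
$\Phi=\sum_l\varphi_l\,\tau f_l$ is nonzero, its lowest nonzero coefficient in
$z$ lies in $\C\otimes\RR_{N+\kappa}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The functions of degree at most $N$ on the fibers form a sheaf on $A$. It
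is a successive extension of $\binom{N+h}{h}$ copies of $\mathcal O_A$. Since
$H^1(A,\mathcal O_A(ND))=0$,
\[
 d_N=\binom{N+h}{h}N^g\,h^0(A,D).
\]
This is a nonzero polynomial in $N$.

(b) The function $F=\vartheta^N\cdot(f\circ\exp)$ is entire by the bound on
the poles. It is a polynomial of degree at most $N$ along $\Lie V$, and
$|F|e^{-N\mathcal H}$ is invariant under $\ker\exp_G$. Every $u$ is the sum of
a bounded vector, an element of $\ker\exp_G$, and a vector in $\Lie V$ of size
$O(1+\|u\|)$. Hence $|F(u)|\le C(1+\|u\|)^Ne^{N\mathcal H(u,u)}$.

(c) Every coefficient of $\Phi$ has degree at most $N+\kappa$ on the fibers.
Let $\Phi_0$ be the lowest nonzero one. The function
$\vartheta(u)^N\vartheta(u+z\beta)^\kappa\,\Phi(z,\exp u)$ is entire in
$(z,u)$, and its lowest coefficient in $z$ is
$\vartheta(u)^{N+\kappa}\Phi_0(\exp u)$. This coefficient is entire, so the
poles of $\Phi_0$ are bounded by $(N+\kappa)\pi^*D$.
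\end{proof}

\section{Prime-by-prime denominators}\label{sec:denominators}

For integers $T\ge2$ and $s\ge0$ put
\[
 \Pi_T(s)=\prod_{\substack{p\le T\\ p\text{ split in }K}}
 p^{\lfloor s/(p-1)\rfloor}.
\]
The split primes fill half of the reduced residue classes modulo the
discriminant of $K$. Mertens' formula in arithmetic progressions
\cite[Theorem~7.3]{Apostol} therefore gives
\[
 \sum_{p\le T,\ p\text{ split}}\frac{\log p}{p-1}=\tfrac12\log T+O(1).
\]
Chebyshev's bounds give $\prod_{p\le T}p\le\lcm(1,\ldots,T)\le e^{O(T)}$.
Consequently
\begin{equation}\label{eq:Pi}
 \log\Pi_T(s)=\tfrac s2\log T+O(T+s).
\end{equation}
The two quotients
\begin{equation}\label{eq:Piquot}
 \frac{\Pi_T(s+s')}{\Pi_T(s)\Pi_T(s')},\qquad\frac{\Pi_T(s+1)}{\Pi_T(s)}
\end{equation}
are integers dividing $\prod_{p\le T}p$.

\subsection{The formal exponential of a CM curve}
Let $E_0$ be an elliptic curve with CM by $K$, given by an integral
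Weierstrass equation over a number field $\Bbbk$. In the parameter $t=-x/y$,
its invariant differential is $\sum_{i\ge1}\alpha_it^{i-1}dt$, with
$\alpha_1=1$ and all $\alpha_i$ integral \cite[Chapter~IV]{Silverman}. Let
$\mathrm e(z)=\sum\mathrm e_iz^i$ be the compositional inverse of
$\sum\alpha_it^i/i$.

Call a prime $p>3$ \emph{favorable} if it is inert in $K$, is unramified in
$\Bbbk$, and does not divide the norm of the discriminant of the equation. All
but finitely many nonsplit primes are favorable. Put
\[
 \gamma_p=\begin{cases}
 0,&p>T,\\
 1/(p^2-1),&p\le T\text{ and }p\text{ is favorable},\\
 1/(p-1),&\text{otherwise}.
 \end{cases}
\]

\begin{lemma}\label{lem:formal}
Let $v$ be a place of $\Bbbk$ above $p$, normalized by $|p|_v=1/p$. Then
$|\mathrm e_i|_v\le p^{\gamma_pi}$ for $i\le T$.
\end{lemma}
\begin{proof}
It suffices to prove
\begin{equation}\label{eq:logcoef}
 |\alpha_i/i|_v\le p^{\gamma_p(i-1)}\qquad(i\le T).
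\end{equation}
Indeed, rescale both variables by an element of absolute value
$p^{-\gamma_p}$ in an extension field. The logarithm becomes integral modulo
$t^{T+1}$, with linear coefficient one, and its inverse has the same property.

For $p>T$, \eqref{eq:logcoef} is clear. In the third case it follows from
$v_p(i)\le(i-1)/(p-1)$.

Let $p$ be favorable. By Deuring's theorem, a CM curve has supersingular
reduction at every good place above a prime that does not split in $K$
\cite[Chapter~13, Theorem~12]{Lang}. The Cartier operator therefore kills the
reduced invariant differential. This means that $\alpha_i$ vanishes in the
residue field whenever $p\mid i$. Since $v$ is unramified,
$|\alpha_i|_v\le1/p$ for these $i$. If $a=v_p(i)\ge1$, then
$|\alpha_i/i|_v\le p^{a-1}$, and
\[
 a-1\le\frac{p^a-1}{p^2-1}\le\frac{i-1}{p^2-1}.\qedhere
\]
\end{proof}

\subsection{Functions along the one-parameter subgroup}

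\begin{lemma}\label{lem:denominators}
Fix $f\in\Q[U]$ and $y\in U(\Qbar)$, and write
$f(y+\exp z\beta)=\sum_sf_sz^s$. For each $T$ there is a positive integer
$\Delta_T\le e^{O(T)}$ such that $\Delta_T\Pi_T(s)f_s$ is an algebraic integer
for $0\le s\le T$.
\end{lemma}
\begin{proof}
Choose $\Bbbk$ so that $y$ and an isogeny $E_0^g\to A$ are defined over it.
This isogeny, followed by translation by $\pi(y)$, makes the parameters
$t=(t_1,\ldots,t_g)$ of $E_0^g$ into formal coordinates at $\pi(y)$. On our
curve,
\[
 t_j=\mathrm e(\beta_jz)\quad\text{with }\beta_j\in\Bbbk .
\]
An element of the local ring of $E_0^g$ at the origin is a quotient of two
integral power series in $t$, the second with nonzero constant term. There is
therefore an integer $q$, depending on the element, such that
$q^{|\nu|+1}$ clears the coefficient of each $t^\nu$.

Trivialize the $V$-torsor $G$ near $\pi(y)$, with fiber coordinates
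$v_1,\ldots,v_h$. Then $f$ is a polynomial in the $v_l$, of some degree $N$,
whose coefficients are regular at $\pi(y)$. An invariant differential on $G$
that restricts to $dv_l$ on $V$ has the form $dv_l-\omega_l$. Here $\omega_l$
is a closed form on $A$, regular at $\pi(y)$. Invariant differentials pull
back to constant multiples of $dz$, so on our curve
\[
 v_l=v_l(y)+\lambda_lz+\int_0^t\omega_l,\qquad\lambda_l\in\Bbbk .
\]
Integration divides the part of total degree $i$ by $i$. It follows that
\[
 f(y+\exp z\beta)=\sum_{i=0}^Nz^iF_i\bigl(\mathrm e(\beta_1z),\ldots,
 \mathrm e(\beta_gz)\bigr),
\]
where $q^{T+1}\lcm(1,\ldots,T)^N$ clears all coefficients of total degree at
most $T$ in the series $F_i$, for one fixed integer $q$.

Let $q'$ be a common denominator of the $\beta_j$, and let $s\le T$. Take the
coefficient of $z^s$ in any monomial in the series $\mathrm e(\beta_jz)$, and
multiply it by $q'^{\,T}$. By Lemma~\ref{lem:formal}, the result has absolute
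value at most $p^{\gamma_ps}$ at every place above $p$.

For split $p\le T$, this is cleared by $p\cdot p^{\lfloor s/(p-1)\rfloor}$.
For favorable $p\le T$, it is cleared by $p^{\lceil T/(p^2-1)\rceil}$. For each
of the finitely many other primes, it is cleared by $p^T$. Apart from
$\Pi_T(s)$, the product of all these factors is $e^{O(T)}$, because
$\sum_p(\log p)/(p^2-1)$ converges.
\end{proof}

\subsection{Tame polynomials}
Consider polynomials $R=\sum r_kz^k\in\Q[z]$ depending on $T$. Call them
\emph{tame} if $\deg R=O(T)$ and there is a positive integer
$\Delta\le e^{O(T)}$ such that every $\Delta\Pi_T(k)r_k$ is an integer of
absolute value at most $e^{O(T)}$. The implied constants must be independent
of $T$.

\begin{lemma}\label{lem:tame}
Tameness is preserved by a bounded number of additions, multiplications,
differentiations, and multiplications by fixed rational numbers. A tame
polynomial is bounded by $e^{O(T)}$ on $|z|\le\sqrt T$. If it is nonzero, then
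\[
 \ord_{z=1}R=O(T/\log T).
\]
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:Piquot}, and the second from
\eqref{eq:Pi}. Write $R=z^kR_0$ with $R_0(0)\ne0$. Then
\[
 |R_0(0)|\ge T^{-k/2}e^{-O(T)},\qquad
 \max_{|z|=\sqrt T}|R_0|\le T^{-k/2}e^{O(T)} .
\]
If $R$ has order $a$ at $1$, Jensen's formula gives
$|R_0(0)|\,T^{a/2}\le\max_{|z|=\sqrt T}|R_0|$. Hence $T^{a/2}\le e^{O(T)}$.
\end{proof}

\section{The auxiliary vector}\label{sec:auxiliary}

We begin the proof of Proposition~\ref{prop:central}. Multiplying all weights
by a positive number amounts to replacing $Q$ by a power. We may therefore
assume $|c_j|\le1/2$.

Fix $\kappa$ such that all entries of $M$ lie in $\RR_\kappa$. Fix $\eta$ with
$0<\eta<\min(\varepsilon/2,1/4)$ such that $2n\eta$ is smaller than every
positive sum $\sum_{j\in J}c_j$. By Lemma~\ref{lem:spaces}(a), we can fix $N$
with
\begin{equation}\label{eq:N}
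 (1-\eta)d_{N+\kappa}\le(1-\eta/2)d_N .
\end{equation}
Fix a basis $\psi_1,\ldots,\psi_{d_N}$ of $\RR_N$.

The only remaining parameter is a large integer $m$, and no implied constant
depends on it. Put
\[
 T=2m,\qquad T_j=\lfloor(1+c_j-\eta)m\rfloor .
\]
Then $0\le T_j\le T$ and $\sum_jT_j\le(1-\eta)nm$.

\begin{lemma}\label{lem:auxiliary}
There are integers $a_{lki}$, not all zero and of absolute value at most
$e^{O(T)}$, such that the functions
\[
 \varphi_l=\sum_{k<m}\sum_{i\le d_N}a_{lki}\,\frac{z^k}{\Pi_T(k)}\,\psi_i,
 \qquad
 \Phi_j=\sum_{l=1}^n\varphi_l\,\tau M_{lj}
\]
satisfy $\ord_z\Phi_j\ge T_j$ in $\Q[U][[z]]$ for every $j$.
\end{lemma}
\begin{proof}
The conditions define a subspace $S$ of the rational vector space of dimension
$nmd_N$ with coordinates $a_{lki}$.

\emph{The number of equations.}
Choose $d_{N+\kappa}$ points $y_\nu\in U(\Qbar)$ such that no nonzero element
of $\C\otimes\RR_{N+\kappa}$ vanishes at all of them. Let $\Bbbk$ be a number
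field over which they are defined. Consider the linear forms
\[
 \ell_{j\nu s}=\Pi_T(s)\,[z^s]\,\Phi_j(z,y_\nu)\qquad(0\le s<T_j)
\]
in the unknowns. They vanish on $S$. Conversely, if they vanish, then
$\ord_z\Phi_j\ge T_j$, by Lemma~\ref{lem:spaces}(c) applied to the lowest
nonzero coefficient of $\Phi_j$. Their common kernel is therefore
$S\otimes\Bbbk$. By \eqref{eq:N} there are at most $(1-\eta/2)nmd_N$ of them,
so
\begin{equation}\label{eq:dimS}
 \dim S\ge\tfrac\eta2\,nmd_N .
\end{equation}

List the forms in order of increasing $s$. Retain those that are not in the
span of their predecessors, and let $\Omega$ be the exterior product of the
retained forms. We estimate $\Omega$ at every place.

\emph{Finite places.}
The coefficient of $a_{lki}$ in $\ell_{j\nu s}$ is zero for $k>s$. For
$k\le s$ it is
\[
 \frac{\Pi_T(s)}{\Pi_T(k)}\,\psi_i(y_\nu)\,
 [z^{s-k}]\,M_{lj}(y_\nu+\exp z\beta).
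\]
By \eqref{eq:Piquot} and Lemma~\ref{lem:denominators}, one positive integer of
size $e^{O(T)}$ makes all these numbers algebraic integers.

\emph{Infinite places.}
Let $\sigma:\Bbbk\to\C$ be an embedding. Since $G$, $\beta$, $M$ and the
$\psi_i$ are rational, $\sigma$ acts on the forms by replacing $y_\nu$ with
$\sigma y_\nu$. Write $\sigma y_\nu=\exp u_\nu$. Replace each retained form by
\[
 \Pi_T(s)\,[z^s]\left(
 \frac{\vartheta(u_\nu+z\beta)^\kappa}{\vartheta(u_\nu)^\kappa}\,
 \Phi_j(z,\sigma y_\nu)\right).
\]
The multiplier has constant term one, so we have added to each form a
combination of its predecessors. These lie in the span of the earlier retained
forms. The exterior product $\sigma\Omega$ is thus unchanged.

The functions $\vartheta(u_\nu+z\beta)^\kappa M_{lj}(\exp(u_\nu+z\beta))$ are
entire, and by Lemma~\ref{lem:spaces}(b) they are bounded by $e^{O(T)}$ on
$|z|=\sqrt T$. Cauchy's inequality and \eqref{eq:Pi} bound every coefficient
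of the new forms by
\[
 \frac{\Pi_T(s)}{\Pi_T(k)}\,T^{-(s-k)/2}e^{O(T)}=e^{O(T)} .
\]

\emph{The small solution.}
By Hadamard's inequality, the absolute projective height of $\Omega$, formed
with Euclidean norms at infinity, is at most $\exp(O(T)\cdot nmd_N)$. A
subspace and its annihilator have the same height, and the height of a
rational subspace is the covolume of its lattice of integer points
\cite[\S\S2.8--2.9]{BG}. The lattice of integer points in $S$ therefore has
covolume at most $\exp(O(T)\cdot nmd_N)$. By \eqref{eq:dimS} and Minkowski's
first theorem, it contains a nonzero vector of size $e^{O(T)}$.
\end{proof}

The finite places were estimated with the unmodified functions, and the
infinite places with their entire multiples. This is legitimate because both
computations concern the same vector $\Omega$.

\section{The Wronskian and its order at the rational point}\label{sec:rank}

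For $f\in\Q[z]\otimes\Q[U]$ put
\[
 f^*(t)=f\bigl(1+t,\exp(-t\beta)\bigr)\in\Q[[t]] .
\]
This is defined because $0\in U$, and $(\nabla f)^*=df^*/dt$. Since the pair
is reduced, every curve
\begin{equation}\label{eq:leaf}
 t\longmapsto\bigl(z_0+t,\ y_0+\exp(-t\beta)\bigr)
\end{equation}
is Zariski dense in $\Ga\times G$. In particular $f\mapsto f^*$ is injective.

\subsection{Stability gives full rank}

\begin{lemma}\label{lem:wronskian}
For large $m$, the Wronskian
$W=\det(\nabla^i\varphi_l)_{0\le i<n,\ 1\le l\le n}$ is nonzero.
\end{lemma}
\begin{proof}
Write
\[
 (\varphi_1,\ldots,\varphi_n)=\sum_{a=1}^r\chi_ab_a,
\]
where the $\chi_a$ form a basis of the $\Q$-span of the $\varphi_l$. The
vectors $b_a\in\Q^n$ are then linearly independent; let $B$ be their span. The
series $\chi_a^*$ are linearly independent over $\Q$, so their Wronskian is
nonzero. Hence
\[
 W_B=\det(\nabla^i\chi_a)_{0\le i<r,\ 1\le a\le r}
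\]
is nonzero. It is a polynomial in $z$ of degree less than $rm$.

Let $J$ be an admissible set attaining $w(B)$. We have
$\Phi_j=\sum_a\chi_a\tau(b_aM_j)$, and $\nabla$ kills the second factors.
Therefore
\[
 \det(\nabla^i\Phi_j)_{0\le i<r,\ j\in J}
 =W_B\cdot\tau\bigl(\det(b_aM_j)_{a\le r,\ j\in J}\bigr).
\]
By \eqref{eq:tau}, the last factor has order zero in $z$. Each application of
$\nabla$ lowers the order in $z$ by at most one. Thus
\[
 rm>\ord_zW_B\ge\sum_{j\in J}T_j-\frac{r(r-1)}2
 \ge\bigl(r+w(B)-r\eta\bigr)m-r^2 .
\]
For large $m$ this gives $w(B)<2n\eta$, so $w(B)\le0$ by the choice of $\eta$.
Stability forces $r=n$. Then $W$ is a nonzero rational multiple of $W_B$.
\end{proof}

\subsection{Elimination of the group variable}
We use the following form of the effective Nullstellensatz \cite{Kollar}. Let
$I$ be an ideal in a polynomial ring over a field, generated by polynomials of
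degree at most $\delta$. There is a number $e$, depending only on $\delta$ and
the number of variables, such that $f^e\in I$ for every $f\in\sqrt I$. If $I$
is the unit ideal, then $1$ is a combination of the generators with
coefficients of degree at most $e$.

\begin{lemma}\label{lem:elimination}
For each $N'$ there is $C$ with the following property. For every nonzero
$F\in\Q(z)\otimes\RR_{N'}$ there are $A_0,\ldots,A_C\in\Q(z)\otimes\RR_C$ with
\[
 \sum_{a=0}^CA_a\nabla^aF=1 .
\]
\end{lemma}
\begin{proof}
Work in the domain $\mathcal A=\Q(z)\otimes\Q[U]$, using one fixed
presentation of $\Q[U]$ as a quotient of a polynomial ring.

No nonzero prime $\mathfrak p$ of $\mathcal A$ is stable under $\nabla$.
Otherwise its contraction to $\Q[z]\otimes\Q[U]$ would be a nonzero proper
stable ideal. Take a complex zero $(z_0,y_0)$ of that ideal. Every element of
the ideal would vanish to infinite order along the curve \eqref{eq:leaf},
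contrary to the density of that curve.

Put $I_a=(F,\nabla F,\ldots,\nabla^aF)$, so that
$\nabla I_a\subseteq I_{a+1}$. Its generators lie in
$\Q(z)\otimes\RR_{N'+a}$. The Nullstellensatz exponent $e$ of $I_a$ is
therefore bounded in terms of $N'$ and $a$.

Suppose that $I_a$ is proper, and let $\mathfrak p$ be a minimal prime over
it. Choose $f_1\in\mathfrak p$ with $\nabla f_1\notin\mathfrak p$. Choose
$f_2\notin\mathfrak p$ in all the other minimal primes over $I_a$, and put
$f=f_1f_2$. Then $f\in\sqrt{I_a}$ and $\nabla f\notin\mathfrak p$. Hence
$\nabla^e(f^e)$ belongs to $I_{a+e}$, while
\[
 \nabla^e(f^e)\equiv e!\,(\nabla f)^e\not\equiv0\pmod{\mathfrak p}.
\]
So $I_{a+e}$ lies in no minimal prime of $I_a$, and its zero set has smaller
dimension. After at most $\dim G$ such steps we reach the unit ideal, at an
index bounded in terms of $N'$. The second part of the Nullstellensatz bounds
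the degrees of the $A_a$.
\end{proof}

\subsection{Small height bounds the order}

\begin{lemma}\label{lem:order}
One has $\ord_tW^*=O(T/\log T)$.
\end{lemma}
\begin{proof}
The Wronskian lies in $\Q[z]\otimes\RR_{N'}$, where $N'=n(N+n)$ is independent
of $m$. Apply Lemma~\ref{lem:elimination} to $F=W$.

Express the equation $\sum A_a\nabla^aW=1$ in fixed bases of the spaces
$\RR_\bullet$. It becomes a solvable linear system over $\Q(z)$, of bounded
size, for the coordinates of the $A_a$. The coordinates of the $\varphi_l$ are
tame polynomials. By Lemma~\ref{lem:tame}, so are the entries of the matrix of
this system and all its minors.

Let $R$ be a nonzero minor of maximal size. Cramer's rule gives an identity
\[
 R(z)=\sum_{a=0}^C\widetilde A_a\nabla^aW,
 \qquad\widetilde A_a\in\Q[z]\otimes\Q[U].
\]
Applying $f\mapsto f^*$ yields $\ord_{z=1}R\ge\ord_tW^*-C$. The last assertion
of Lemma~\ref{lem:tame} completes the proof.
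\end{proof}

\section{Arithmetic and analytic estimates for the same vectors}\label{sec:vectors}

\begin{proof}[Proof of Proposition~\ref{prop:central}]
Write $\varphi^*=(\varphi_1^*,\ldots,\varphi_n^*)$ and put
\[
 s_0=\ord_tW^*+n-1=O(T/\log T),\qquad
 \mathbf v_s=[t^s]\varphi^*\in\Q^n\quad(0\le s\le s_0).
\]
We take $m$ so large that $s_0\le T$.

\emph{Rank.}
The vectors $\mathbf v_s$ span $\Q^n$. Otherwise a nonzero rational
combination of the $\varphi_l^*$ would have order greater than $s_0$. Their
Wronskian $W^*$ would then have order greater than $s_0-(n-1)$, contrary to
the definition of $s_0$.

\emph{Denominators.}
We have
\[
 \varphi_l^*=\sum_{k,i}a_{lki}\,\frac{(1+t)^k}{\Pi_T(k)}\,
 \psi_i(\exp(-t\beta)).
\]
Let $\Delta_T$ be a common integer supplied by Lemma~\ref{lem:denominators}
for the functions $\psi_i$ at $y=0$. Put
$\Delta=\Delta_T\,\Pi_T(m)\,\Pi_T(s_0)$. Then $\Delta\mathbf v_s\in\Z^n$ for
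all $s\le s_0$. By \eqref{eq:Pi} and the bound on $s_0$,
\begin{equation}\label{eq:arith}
 \log\Delta=\tfrac m2\log T+O(T).
\end{equation}

\emph{Size.}
Put $Y(z)=\exp((1-z)\beta)$, so that $Y(z)+\exp z\beta=\theta$. Define
\[
 F_j(z)=\vartheta((1-z)\beta)^N\sum_l\varphi_l(z,Y(z))\,M_{lj}(\theta).
\]
By Lemmas~\ref{lem:spaces}(b) and~\ref{lem:tame}, this function is entire and
is bounded by $e^{O(T)}$ on $|z|=\sqrt T$.

The sum over $l$ equals $\Phi_j(z,Y(z))$. Since $\theta\in U$, the function
$\Phi_j$ is holomorphic near $(0,\theta)$, and it is divisible there by
$z^{T_j}$. As $Y(0)=\theta$, the function $F_j$ vanishes to order at least
$T_j$ at $z=0$. Schwarz's lemma gives
\[
 \max_{|z|\le2}|F_j|\le T^{-T_j/2}e^{O(T)} .
\]
Since $\vartheta(0)\ne0$, the factor $\vartheta(-t\beta)^N$ is bounded away
from zero on a fixed small disk about $t=0$. On that disk
\[
 \varphi^*(t)M_j(\theta)=\vartheta(-t\beta)^{-N}F_j(1+t).
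\]
Cauchy's inequality now gives, for $s\le s_0$,
\begin{equation}\label{eq:analytic}
 |\mathbf v_sM_j(\theta)|\le T^{-T_j/2}e^{O(T)} .
\end{equation}

\emph{Choice of $m$.}
Given a large $Q$, take the least $m$ with $(2m)^{m/2}\ge Q$. Then
$\frac m2\log T=(1+o(1))\log Q$ and $T=o(\log Q)$. By \eqref{eq:arith} and
\eqref{eq:analytic},
\[
 |\Delta\mathbf v_sM_j(\theta)|\le T^{(m-T_j)/2}e^{O(T)}
 \le Q^{-c_j+\eta+o(1)} .
\]
Since $\eta<\varepsilon/2$, any $n$ independent vectors among the
$\Delta\mathbf v_s$ have the required property.
\end{proof}

\section{The choice of weights and conclusion}\label{sec:conclusion}

\subsection{One linear form}
Let $n\ge2$, and let $f_1,\ldots,f_n\in\Q[U]$ be linearly independent over
$\Q$. Take $M_1=(f_1,\ldots,f_n)^{\mathsf T}$. For $j\ge2$, take $M_j$ to be
the $j$th coordinate column. Then $\det M=f_1\ne0$. Use the weights
\[
 c=(n-1,-1,\ldots,-1).
\]
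The column $M_1$ does not annihilate any nonzero rational row vector. Every
nonzero rational subspace $B$ therefore has an admissible set containing $1$,
and $w(B)=n-\dim B$. So $(M,c)$ is stable. For every large $Q$,
Proposition~\ref{prop:central} supplies $n$ independent vectors $b\in\Z^n$
with
\begin{equation}\label{eq:oneform}
 \Bigl|\sum_lb_lf_l(\theta)\Bigr|\le Q^{1-n+\varepsilon},
 \qquad|b_j|\le Q^{1+\varepsilon}\quad(j\ge2).
\end{equation}

\begin{lemma}\label{lem:generic}
No nonzero $f\in\Q[U]$ vanishes at $\theta$. Evaluation at $\theta$ is
therefore an isomorphism from $\Q(G)$ onto $\Q(\theta)$.
\end{lemma}
\begin{proof}
Such an $f$ would be nonconstant. Apply \eqref{eq:oneform} with
$(f_1,f_2)=(f,1)$ and $\varepsilon=1/2$. The first inequality reads
$|b_2|\le Q^{-1/2}$. Both vectors would have $b_2=0$, contrary to their
independence.
\end{proof}

For abelian $G$, this lemma is contained in the theorem of Philippon and
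W\"ustholz. We need it only as a step toward the quantitative statements.

\begin{proof}[Proof of Theorem~\ref{main:linear}]
We may assume $n\ge2$. Choose a reduced pair by Lemma~\ref{lem:reduced}. After
multiplying the $\xi_l$ by a common nonzero number, we have
$\xi_l=f_l(\theta)$ with $f_l\in\Q[U]$. The $f_l$ are linearly independent
over $\Q$. Use \eqref{eq:oneform} with $\varepsilon$ replaced by a small
$\delta>0$.

Let $x\in\Z^n$ be nonzero. Together with some $n-1$ of the vectors $b$, it
forms a nonsingular integer matrix. Replace the first column by the
combination of all the columns with coefficients $\xi_1,\ldots,\xi_n$. The
determinant is multiplied by $\xi_1\ne0$. Expanding it gives
\[
 |\xi_1|\le n!\Bigl(\Bigl|\sum_lx_l\xi_l\Bigr|\,Q^{(n-1)(1+\delta)}
 +\|x\|\,Q^{-1+(n-1)\delta}\Bigr).
\]
Take $Q=(C\|x\|)^{1/(1-(n-1)\delta)}$. Here $C$ is a constant so large that
\eqref{eq:oneform} applies and the second term contributes at most
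$|\xi_1|/2$. Then
\[
 \Bigl|\sum_lx_l\xi_l\Bigr|\gg
 \|x\|^{-(n-1)(1+\delta)/(1-(n-1)\delta)} .
\]
For small $\delta$ this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mahler}]
The group $G$ is geometrically irreducible, so $\Q$ is algebraically closed in
$\Q(G)$. By Lemma~\ref{lem:generic}, every irrational $\xi\in\FK$ is
transcendental.

Theorem~\ref{main:linear}, applied to the monomials of degree at most $d$ in
$\xi_1,\ldots,\xi_t$, gives the stated measure. For $t=1$ it gives
$w_d(\xi)\le d$, and the box principle gives equality. Finally, every real
transcendental number satisfies
\[
 \frac{w_d}{w_d-d+1}\le w_d^*\le w_d ,
\]
the first inequality being due to Wirsing \cite[Chapter~3]{Bugeaud}. Hence
$w_d^*(\xi)=d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:values}]
Let $\Lambda$ be the lattice and $K$ its CM field. The lattice $\Lambda/\beta$
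has the rational invariants $\beta^4g_2$ and $\beta^6g_3$. The values at $1$
of its three Weierstrass functions are
\[
 \beta^2\wp(\beta),\qquad\beta^3\wp'(\beta),\qquad\beta\zeta(\beta).
\]
Since $\beta^2$ is rational, it suffices to treat $\beta=1$.

Let $G$ be the universal vector extension of the curve. It is of type $K$.
Away from the fiber over the origin, its exponential map is
\[
 (z,w)\longmapsto(\wp(z),\wp'(z),w+\zeta(z)).
\]
Take the tangent vector $(1,0)$. The pair is reduced, because the functions
$z$, $\wp(z)$, $\zeta(z)$ are algebraically independent over $\C$. By
Lemma~\ref{lem:generic}, $\theta$ lies outside the omitted fiber, and its
three coordinates are irrational elements of $\FK$.
Corollary~\ref{cor:mahler} with $d=1$ applies to them.

The map $(\operatorname{sl},\operatorname{sl}')$ is the exponential map of the
genus one curve $y^2=1-x^4$ with origin $(0,1)$. This curve has CM by $\Q(i)$,
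and the same argument applies.
\end{proof}

\subsection{Systems of linear forms}
Let $L_1,\ldots,L_n$ be as in Theorem~\ref{main:subspace}, with coefficients
in the field of a reduced pair. Invert their coefficient matrix and clear
denominators. We obtain a matrix $M$ over $\Q[U]$ with $\det M\ne0$, and a
real $\gamma\ne0$, such that
\begin{equation}\label{eq:inverse}
 \gamma x=\sum_jL_j(x)M_j(\theta)
\end{equation}
for all column vectors $x$.

\begin{proposition}\label{prop:parametric}
Let $\sum_jc_j=0$ and $\delta>0$. There is a proper subspace of $\Q^n$ that,
for all sufficiently large $Q$, contains every $x\in\Z^n$ with
\[
 |L_j(x)|\le Q^{c_j-\delta}\qquad(1\le j\le n).
\]
\end{proposition}
\begin{proof}
Renumber so that $c_1\ge\cdots\ge c_n$. For a nonzero rational subspace $B$,
regard the columns $M_j$ as linear forms on $B\otimes\Q(G)$. Let $J(B)$ be the
set of indices $j$ for which $M_j$ is not in the span of
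$M_1,\ldots,M_{j-1}$ on this space. This greedy set is admissible and attains
$w(B)$. A linear relation on $B$ remains valid on any subspace, so
\begin{equation}\label{eq:greedy}
 B'\subseteq B\quad\Longrightarrow\quad J(B')\subseteq J(B).
\end{equation}

The ratio $w(B)/\dim B$ takes finitely many values. Let $\rho$ be its minimum;
then $\rho\le0$ because $w(\Q^n)=0$. Fix a subspace $B$ of least dimension
attaining $\rho$. Put $r=\dim B$ and $J=J(B)$, and choose a $\Z$-basis
$b_1,\ldots,b_r$ of $B\cap\Z^n$.

Give the matrix $(b_aM_j)_{a\le r,\,j\in J}$ the weights $c_j-\rho$. They have
sum zero. By \eqref{eq:greedy}, a proper nonzero $B'\subset B$ has weight
$w(B')-\rho\dim B'$ for these data. This is positive by the choice of $B$, so
the data are stable. For every large $Q$, Proposition~\ref{prop:central} gives
$r$ independent vectors $b\in B\cap\Z^n$ with
\[
 |bM_j(\theta)|\le Q^{-c_j+\rho+\delta/2}\le Q^{-c_j+\delta/2}
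 \qquad(j\in J).
\]

If $j\notin J$, the form $M_j$ is, on $B$, a fixed $\Q(G)$-linear combination
of forms $M_i$ with $i\in J$ and $i<j$. Its coefficients are finite at
$\theta$ by Lemma~\ref{lem:generic}, and $c_i\ge c_j$. The same bound therefore
holds for every $j$, up to a constant factor.

For $x$ as in the statement, \eqref{eq:inverse} now gives
$|bx|=O(Q^{-\delta/2})$. The integer $bx$ is thus zero for large $Q$. These
vectors $b$ span $B$, so $x$ lies in the annihilator of $B$, which is
independent of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:subspace}]
It suffices to treat solutions for which $Q=\|x\|$ is large. Put
\[
 c_j'=\max\Bigl\{\frac{\log|L_j(x)|}{\log Q},\ -n-\varepsilon\Bigr\},
\]
with $\log0=-\infty$. For large $Q$ we have $c_j'\le1+1/n$. Moreover
$\sum_jc_j'\le-\varepsilon$. This is the assumed inequality if no $c_j'$
equals $-n-\varepsilon$, and otherwise it follows from the upper bound just
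given.

Round each $c_j'$ up to a multiple $c_j''$ of $\varepsilon/(2n)$. Only
finitely many tuples $c''$ occur, and each has sum at most $-\varepsilon/2$.
For each tuple put
\[
 \delta=-\frac1n\sum_jc_j''>0,\qquad c_j=c_j''+\delta .
\]
Then $\sum_jc_j=0$ and $|L_j(x)|\le Q^{c_j-\delta}$.
Proposition~\ref{prop:parametric} places all large solutions with this tuple
in one proper subspace.
\end{proof}

\section{Order of choices and limits of the method}\label{sec:audit}

The parameters are fixed in the order
\[
 (G,\beta,D);\qquad(M,c,\varepsilon);\qquad\eta;\qquad N;\qquad Q;\qquad m .
\]
The points $y_\nu$ and the constant of Lemma~\ref{lem:elimination} are fixed
with $N$. Each error term is $O(T)$, with a constant depending on the data up
to $N$, whereas the main terms have order $T\log T$.

The construction works at every large $Q$. It does not start from a supposed
sequence of exceptional approximations, as the proofs in \cite{CC,OAI} do. All
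its constants come from explicit estimates and the effective Nullstellensatz.
The constant in Theorem~\ref{main:linear} can therefore be computed from
$\varepsilon$, a reduced pair, and the functions $f_l$. The same is true of
the denominator thresholds in Theorem~\ref{main:values}. We make no such claim
for Theorem~\ref{main:subspace}.

Complex multiplication is used only in Section~\ref{sec:denominators}. For a
curve over $\Q$ without it, the supersingular primes have density zero. The
denominator bound then has size $T^{s+o(s)}$ for $s\asymp T$, while the
analytic gain remains $T^{s/2}$, and Lemma~\ref{lem:auxiliary} loses its height
bound. The same loss prevents us from combining two different CM fields.

Rationality is used in the count \eqref{eq:dimS}. If the data were defined only
over a number field, a rational auxiliary vector would have to satisfy all the
conjugate equations, and there would be too few unknowns. The present argument
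leaves both cases open.

\end{document}
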